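\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[a4paper,textwidth=14.5cm,textheight=22.5cm,centering]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\I}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\divv}{\operatorname{div}}
\newcommand{\an}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\allowdisplaybreaks[2]

\title{Fluctuating Hydrodynamics without Detailed Balance\\
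on Stretched-Exponential Scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A nonlinear diffusion equation, local equilibrium and Gaussian
nonequilibrium fluctuations are derived for arbitrary translation-invariant,
inversion-symmetric, finite-range perturbations of the symmetric simple
exclusion process, in every dimension $d\ge1$. No detailed balance, gradient
condition or attractiveness is assumed, and the invariant measures are
unknown. For a perturbation of strength $\delta$, all errors are of order
$N^{-1/3}$, uniformly over the length scales
$\delta^{-1}\le N\le\exp(\delta^{-\gamma})$. The perturbation may therefore be
as large as an inverse power of $\log N$, and the transport coefficients are
resolved beyond all orders in $\delta$. It is also shown that every
stationary measure is stretched-exponentially close to a mixture of the
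members of a single family indexed by the density. The limit $N\to\infty$ at
fixed $\delta$ is not obtained.

The proof compares the evolution of a product of occupation variables with
the product of their exact evolutions. This gives a renewal equation in a
Banach algebra of truncated power series, from which it follows that the
perturbation series grows at most polylogarithmically in time, to all orders.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

Fluctuating hydrodynamics predicts that a homogeneous lattice gas with one
conservation law and no preferred direction is described on large scales by a
nonlinear diffusion equation, and that its fluctuations solve the linearized
equation driven by a conservative noise. The prediction does not require
detailed balance. Indeed, its best known consequence, the generic appearance
of long-range correlations, concerns dynamics which violate detailed
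balance~\cite{GLMS,GLS}. The standard rigorous methods, on the other hand,
start from an explicit family of invariant Gibbs measures, and a generic
change of the jump rates destroys this family.

In this paper, we derive the predicted equations for all small local
perturbations of the symmetric simple exclusion process (SSEP) that respect
translations and inversion. The results are quantitative, hold in every
dimension, and cover length and time scales which are stretched-exponentially
large in the inverse strength of the perturbation.

\subsection{The model and the hydrodynamic problem}

Fix $d,R\ge1$. A configuration is a map $\eta:\Z^d\to\{0,1\}$. We write $|x|$
for the $\ell^1$ norm, $e_1,\dots,e_d$ for the canonical basis, and
$b(x,i):=\{x,x+e_i\}$ for the bonds. For a function $f$ of the configuration,
let $f^b$ be obtained by exchanging the two occupation variables of $b$, and
set
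\[
\nabla_bf:=f^b-f,\qquad \tau_xf(\eta):=f(\eta(x+\cdot)),\qquad
\mathsf R_af(\eta):=f(\eta(a-\cdot)).
\]
Let $g_1,\dots,g_d$ be functions of $(\eta(x))_{|x|\le R}$ with $|g_i|\le1$,
and put $g_{b(x,i)}:=\tau_xg_i$. Our only structural assumption is inversion
symmetry,
\begin{equation}\label{eq:symmetry}
\mathsf R_0\,g_b=g_{-b}\qquad\text{for every bond }b.
\end{equation}
For $0<\delta<1$, let $(\eta_t)_{t\ge0}$ be the Feller process with generator
\begin{equation}\label{eq:generator}
L_\delta=\sum_b(1+\delta g_b)\nabla_b=:L_0+\delta V .
\end{equation}
The class contains the high-temperature Kawasaki dynamics with
direction-dependent temperatures; see \cite{GLMS,CGLV} for such anisotropic
models. A typical member is neither reversible, nor of gradient type, nor
attractive.

On the diffusive scale $(x,t)\sim(N,N^2)$, the current generated by $\delta V$
has nominal size $\delta N$. Direct perturbation arguments thus stop at
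$N\sim\delta^{-1}$. To go further, one has to show that the local law of the
process is inversion-symmetric up to an error of order $1/N$, and to identify
this error as a multiple of the density gradient. The symmetry of the rates
does not imply this by itself, because the initial law is not symmetric.

\subsection{The effective equations}

Let $\rho_*\in C_b^\infty(\R^d;[0,1])$, and let $\eta_0$ have independent
coordinates with $\E\eta_0(x)=\rho_*(x/N)$. The fluctuation field is
\[
\zeta^N_t(\varphi):=N^{-d/2}\sum_{x\in\Z^d}\varphi(x/N)
\bigl(\eta_{tN^2}(x)-\E\eta_{tN^2}(x)\bigr),\qquad\varphi\in C_c^\infty(\R^d).
\]
Given a diffusion matrix $D(\rho)$ and a nonnegative definite matrix
$\sigma(\rho)$, consider
\begin{align}
\partial_t\rho&=\divv\bigl(D(\rho)\grad\rho\bigr),\qquad\rho_0=\rho_*,
\label{eq:pde}\\
\partial_t\xi&=\sum_{i,l}\partial_{y_i}\partial_{y_l}\bigl(D_{il}(\rho)\xi\bigr)
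+\divv\bigl(\sqrt{2\sigma(\rho)}\,\dot W\bigr).\label{eq:spde}
\end{align}
Here $\dot W$ is an $\R^d$-valued space--time white noise, and $\xi_0$ is an
independent spatial white noise with intensity $\rho_*(1-\rho_*)$. The meaning
of \eqref{eq:spde} is that
\[
\xi_t(\varphi)=\xi_0(\psi_0)-\int_0^t\!\!\int
\grad\psi_s\cdot\sqrt{2\sigma(\rho_s)}\,W(ds,dy),
\]
where $\psi$ solves the backward equation
\begin{equation}\label{eq:backward}
\partial_s\psi+\sum_{i,l}D_{il}(\rho_s)\,\partial_{y_i}\partial_{y_l}\psi=0
\quad\text{on }[0,t],\qquad\psi_t=\varphi .
\end{equation}
No Einstein relation between $D$ and $\sigma$ is imposed.

\subsection{Main results}

\begin{thm}\label{thm:main}
There exist $\gamma,\delta_0>0$, depending only on $d$ and $R$, with the
following property. For every $\delta\in(0,\delta_0]$ and every $(g_i)$ as
above satisfying \eqref{eq:symmetry}, there are a matrix-valued polynomial
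$D$, a continuous nonnegative definite matrix $\sigma$ on $[0,1]$, and
translation-invariant probability measures $\mu_\rho$ of density
$\rho\in[0,1]$, such that
\begin{equation}\label{eq:coefficients}
\|D-\Id\|_{C^8([0,1])}
+\sup_{\rho\in[0,1]}|\sigma(\rho)-\rho(1-\rho)\Id|\le\delta^{1/2},
\end{equation}
and the following holds for every $\rho_*\in C_b^\infty(\R^d;[0,1])$ and every
\[
\delta^{-1}\le N\le\exp(\delta^{-\gamma}).
\]
\begin{enumerate}
\item[(i)] For every local function $f$, $t\in(0,1]$ and $x\in\Z^d$,
\begin{equation}\label{eq:main_mean}
\bigl|\E\,\tau_xf(\eta_{tN^2})-\mu_{\rho_t(x/N)}(f)\bigr|
\le Ct^{-1/4}N^{-1/3}.
\end{equation}
\item[(ii)] For $t_1,\dots,t_k\in[0,1]$,
$\varphi_1,\dots,\varphi_k\in C_c^\infty(\R^d)$ and $G\in C_b^3(\R^k)$,
\begin{equation}\label{eq:main_clt}
\Bigl|\E\,G\bigl((\zeta^N_{t_l}(\varphi_l))_{l\le k}\bigr)
-\E\,G\bigl((\xi_{t_l}(\varphi_l))_{l\le k}\bigr)\Bigr|
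\le CN^{-1/3}\|G\|_{C_b^3}.
\end{equation}
\end{enumerate}
The constant $C$ depends only on $d,R,\rho_*$ and on $f$, respectively
$\varphi_1,\dots,\varphi_k$.
\end{thm}

Taking $f=\eta(0)$ in (i) shows that the mean density follows \eqref{eq:pde}.
The coefficients $D$ and $\sigma$ depend neither on $N$ nor on $\rho_*$, and
the profile may touch $0$ and $1$. At the upper end of the range of $N$, the
errors are smaller than every power of $\delta$. Hence the theorem sees the
full nonlinearity of \eqref{eq:pde} and the full correction to the noise, and
not only their SSEP values.

The same measures describe all steady states of the infinite system. We write
$\chi_A:=\prod_{x\in A}\eta(x)$ for finite $A\subset\Z^d$.

\begin{thm}\label{thm:stationary}
In the setting of Theorem~\ref{thm:main}, let $\mu$ be any stationary measure
of \eqref{eq:generator}, not necessarily translation-invariant. There is a
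probability measure $\pi$ on $[0,1]$ such that
\[
\Bigl|\mu(\chi_A)-\int\mu_\rho(\chi_A)\,\pi(d\rho)\Bigr|
\le\exp(-\delta^{-\gamma})
\]
whenever $|A|\le\delta^{-\gamma}$ and
$A\subset\{x:|x|\le\exp(\delta^{-\gamma})\}$.
\end{thm}

We stress that we do not prove the hydrodynamic limit $N\to\infty$ at fixed
$\delta$, nor exact uniqueness of the steady states. The source of the
restriction is described in Remark~\ref{rem:restriction}.

\subsection{A renewal equation for the perturbation series}

We replace $\delta$ by a formal variable $z$ with $z^{m+1}=0$. Only
polynomials of degree $O(m)$ in the occupation variables then occur. Let $P_t$
be the resulting semigroup and $u_t(x):=P_t\eta(x)$. The natural guess for
$P_t\chi_A$ is the product $\prod_{x\in A}u_t(x)$. Each factor solves the
backward equation exactly, so the dangerous drift $zV$ does not appear in the
defect of the product. What remains is a carr\'e du champ term of size
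$t^{-3/2}$, which is integrable. This gives a renewal equation for $P_t$ with
a small kernel.

The kernel commutes with point reflections, and the current is odd under such
a reflection. An odd polynomial vanishes on constant profiles, so its value at
$u_t$ is of the order of the gradient of $u_t$. This bounds the current by
$t^{-1/2}$, which in turn gives the bounds on $u_t$ that were used to estimate
the kernel. The loop closes with losses that are polynomial in $m$ and
$\log t$. A further step of the expansion gives Fick's law. We finally take $m$
to be a small power of $1/\delta$. The true semigroup is a contraction in the
supremum norm, so the truncation error accumulates only linearly in time.

\subsection{Related work}

The entropy methods of Guo, Papanicolaou and Varadhan and of Yau, and the
non-gradient method of Varadhan and Quastel, are presented in \cite{KL,Spohn}.
Speed-change exclusion processes were treated by Funaki, Uchiyama and
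Yau~\cite{FUY} under detailed balance for Bernoulli measures, and by Varadhan
and Yau~\cite{VY} for mixing Gibbs measures. Funaki, Gu and Wang~\cite{FGW}
obtained rates in the first case.

For nonequilibrium fluctuations, Chang and Yau~\cite{CY} treated
one-dimensional Ginzburg--Landau models, and Landim and
Sethuraman~\cite{LS} recently treated reversible gradient exclusion processes
in $d\le3$. The published results closest to ours allow unknown invariant
measures, with a perturbation that is polynomially small in $N$. Jara and
Menezes~\cite{JM} prove Gaussian fluctuations in $d\le3$ for a space-dependent
asymmetry of strength $1/N$. Yang~\cite{Yang} derives the KPZ equation in
$d=1$ in the presence of a general weak speed-change drift. Those works do not
assume \eqref{eq:symmetry}. Here this symmetry is what permits perturbations
of strength $(\log N)^{-1/\gamma}$. For coupled map lattices with a conserved
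energy, diffusion was proved at fixed small coupling by Bricmont and
Kupiainen~\cite{BK} through a renormalization group argument.

Equations \eqref{eq:pde}--\eqref{eq:spde} without detailed balance were
studied formally in \cite{GLMS,GLS,ELS}. Low-order expansions of steady states
around the SSEP appear in \cite{GLMS,LT}. Our use of duality belongs to the
correlation function method of De Masi and Presutti~\cite{DP}, and
Lemma~\ref{lem:stirring} is a version of estimates in \cite{DP,FPSV} with
explicit dependence on the number of particles. Truncating a possibly
divergent series at an order that depends on the small parameter is the
classical device of Nekhoroshev~\cite{Nek}. The last step in the proof of
\eqref{eq:main_clt} is a finite-dimensional case of the Lindeberg--Trotter
comparison with a Gaussian continuation, which Gess and
Konarovskyi~\cite{GK} developed on path space for the SSEP.

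\paragraph{Organization of the paper.}
Section~\ref{sec:notation} introduces the algebra of truncated series and an
estimate for the stirring process. Section~\ref{sec:renewal} contains the
renewal equation and the a priori bounds. Local equilibrium and Fick's law are
derived in Section~\ref{sec:fick}, and the two theorems are proved in
Section~\ref{sec:proofs}.

\section{Notation and preliminaries}\label{sec:notation}

This section fixes the parameters and norms and records the facts about the
unperturbed dynamics that will be needed.

\subsection{General notation}

Let $r_0$ be the number of sites with $|x|\le R$. The integer $m$ is always
assumed to be sufficiently large in terms of $d$ and $R$. We set
\[
n:=(r_0+1)m,\qquad T:=e^m,\qquad\theta:=m^{72},\qquad\lambda:=m^{-p},
\]
where $p\ge100$ will be fixed in Proposition~\ref{prop:apriori}. Constants $C$
depend only on $d$ and $R$ unless stated otherwise. The symbol $\Lambda$
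denotes a quantity $Cm^c$ with $c=c(d,R)$ and may change from line to line.
Until $p$ is fixed, $C$ and $c$ do not depend on $p$.

We write $\an t:=(1+t)^{1/2}$, $\partial_i:=\tau_{e_i}-1$,
$\partial_i^*:=\tau_{-e_i}-1$ and $\Delta:=-\sum_i\partial_i^*\partial_i$. The
same symbols denote the corresponding difference operators on functions on
$\Z^d$. The kernel $p_t$ of $e^{t\Delta}$ satisfies the standard bounds
\begin{equation}\label{eq:heat}
\sum_y|\partial^kp_t(y)|\,(1+|y|/\an t)^3\le C\an t^{-k},\qquad k=0,1,2,
\end{equation}
where $\partial^k$ is any product of $k$ differences. For a kernel $q$ on
$\Z^d$, put $q*f:=\sum_yq(-y)\tau_yf$.

\subsection{Truncated power series}

Let $\cB$ be the commutative Banach algebra of sums
\[
f=\sum_{k=0}^m\sum_Af_{k,A}\,z^k\chi_A,\qquad
\|f\|:=\sum_{k,A}\lambda^k|f_{k,A}|<\infty,
\]
with the rules $z^{m+1}=0$ and $\chi_A\chi_B=\chi_{A\cup B}$. Exchanges,
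translations and reflections act on $\cB$ as isometric automorphisms. Let
$r(A):=\max_{x\in A}|x|$ and $r(\emptyset):=0$. For $\ell\in[1,\infty]$ and
$t\ge0$, define
\begin{gather*}
\|f\|_\ell:=\sum_{k,A}\lambda^k|f_{k,A}|\,(1+r(A)/\ell)^{3/2},\qquad
[f]_\ell:=\sum_b\|\nabla_bf\|_\ell,\\
\tn f_{t,\ell}:=\|f\|_\ell+\an t[f]_\ell,\qquad\tn f_t:=\tn f_{t,\an t}.
\end{gather*}
The choice $\ell=\infty$ gives the unweighted norm. For $s\le t$ and
$\ell\le\ell'$, we have
\begin{equation}\label{eq:norms}
\begin{gathered}
\|f^b\|_\ell\le3\|f\|_\ell,\qquad
\tn{\tau_xf}_{t,\ell}\le(1+|x|/\ell)^{3/2}\tn f_{t,\ell},\\
\tn f_{t,\ell'}\le\frac{\an t}{\an s}\tn f_{s,\ell},\qquad
\tn f_{t,\ell}\le(\ell'/\ell)^{3/2}\tn f_{t,\ell'}.
\end{gathered}
\end{equation}
The bound for $\tau_x$ also holds for $\|\cdot\|_\ell$. Since
$r(A\cup B)=\max\{r(A),r(B)\}$, the weight in a product needs to be placed on
one factor only:
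\begin{equation}\label{eq:oneweight}
\Bigl\|\prod_lf_l\Bigr\|_\ell\le\sum_l\|f_l\|_\ell\prod_{l'\ne l}\|f_{l'}\|.
\end{equation}
We will also use the identity
\begin{equation}\label{eq:telescoping}
\prod_l(f_l+v_l)-\prod_lf_l-\sum_lv_l\prod_{l'\ne l}f_{l'}
=\sum_{i<l}v_iv_l\prod_{l'<i}(f_{l'}+v_{l'})\prod_{l'>i,\,l'\ne l}f_{l'}.
\end{equation}

\begin{lem}\label{lem:product}
Let $k\le n$ and $M\ge1$. If $\|f_l\|\le(1+1/n)a_l$ and
$\tn{f_l}_{t,\ell}\le Ma_l$ for $l\le k$, then
\[
\tn{f_1\cdots f_k}_{t,\ell}\le Cn^2M^2a_1\cdots a_k .
\]
This remains true if the product is formed without the rule $z^{m+1}=0$.
\end{lem}

\begin{proof}
Apply \eqref{eq:oneweight} to the product and to each term of
\[
\nabla_b(f_1\cdots f_k)=\sum_lf_1^b\cdots f_{l-1}^b\,(\nabla_bf_l)\,
f_{l+1}\cdots f_k .
\]
Then sum over $b$ and use $(1+1/n)^n\le e$.
\end{proof}

Let $\cB_q$ be the closed span of the monomials $z^k\chi_A$ with
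$|A|\le q+r_0k$. Then $\cB_q\cB_{q'}\subset\cB_{q+q'}$ and
$z\cB_q\subset\cB_{q-r_0}$. We work in $\cX:=\cB_m$, where all monomials have
$|A|\le n$. Thus $[f]_\ell\le Cn\|f\|_\ell$ on $\cX$. Every monomial of
$\nabla_bf$ contains an endpoint of $b$. Multiplying such a monomial by $g_b$
increases its norm $\|\cdot\|_\ell$ by at most a factor $C$, and its degree by
at most $r_0$. Consequently,
\begin{equation}\label{eq:bounded}
\|L_0f\|_\ell+\|Vf\|_\ell\le Cn\|f\|_\ell,\qquad f\in\cX,
\end{equation}
and $L:=L_0+zV$ preserves each $\cB_q$. We set $P_t:=e^{tL}$ and
$P_t^0:=e^{tL_0}$ on $\cX$. By \eqref{eq:symmetry}, these operators commute
with all $\tau_x$ and all $\mathsf R_a$.

Fix $a\in\{e_1,\dots,e_d\}$ and call $f$ \emph{odd} if $\mathsf R_af=-f$. All
estimates will be uniform in $a$. We say that every $f\in\cX$ has type $0$,
and that odd elements also have type $1$. The \emph{atoms} of type $0$ and $1$
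are, respectively,
\[
\alpha=\lambda^{-k}z^k\chi_A,\qquad
\alpha=\lambda^{-k}z^k(\chi_A-\chi_{a-A}),\qquad\text{where }z^k\chi_A\in\cX .
\]
Their size is $\ell_\alpha=\ell_A:=\sqrt\theta+r(A)$. An element of type $\nu$
is a sum $f=\sum c_\alpha\alpha$ of atoms of type $\nu$, with
$c_\alpha=2^{-\nu}\lambda^kf_{k,A}$. We define the moments
\[
M_q(f):=\sum_{k,A}\lambda^k|f_{k,A}|\,\ell_A^q .
\]
If $h\ge0$ is nondecreasing and $h(yx)\le Cy^{3/2}h(x)$ for $y\ge1$, then
\begin{equation}\label{eq:atoms}
\sum_{k,A}\lambda^k|f_{k,A}|\,h(\ell_A)\le Ch(\ell)\|f\|_\ell,
\qquad\sqrt\theta\le\ell<\infty,
\end{equation}
because $\ell_A\le\ell(1+r(A)/\ell)$.

\subsection{Stirring and independent walks}

Let $X_1,\dots,X_k$ be labelled particles of the stirring process, in which
the contents of each bond are exchanged at rate one, started from distinct
sites $x_1,\dots,x_k$. Each $X_i$ is a random walk with kernel $p_t$, and
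\[
P_t^0\chi_{\{x_1,\dots,x_k\}}=\E\,\chi_{\{X_1(t),\dots,X_k(t)\}}.
\]
We recall Liggett's inequality \cite[Proposition VIII.1.7]{Liggett}: for
$i\ne l$ and $S\subset\Z^d$,
\[
\p\{X_i(t)\in S,\,X_l(t)\in S\}\le\p\{X_i(t)\in S\}\,\p\{X_l(t)\in S\}.
\]

\begin{lem}\label{lem:stirring}
The total variation distance between the law of $(X_i(\theta))_{i\le k}$ and
that of $k$ independent walks with the same starting points is at most
$Ck^2\theta^{-1/12}$.
\end{lem}

\begin{proof}
Let $h\ge1$ be an integer. Two sites at distance at most $h$ lie in a common
slab $\{jh\le y_1<(j+2)h\}$, $j\in\Z$. Summing Liggett's inequality over the
slabs gives
\begin{equation}\label{eq:pair}
\p\{|X_i(t)-X_l(t)|\le h\}\le Ch/\an t .
\end{equation}

We use the priority coupling of \cite{DP}. Let $Y_i(0)=x_i$, and let $Y_i$ copy
the jumps of $X_i$ in each direction $e$, except while $X_i+e$ is occupied by
some $X_l$ with $l<i$. During such times, $Y_i$ jumps by $e$ according to an
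independent clock of rate one. No two of the $Y_i$ jump simultaneously and
each jump has rate one, so the $Y_i$ are independent walks. The martingale
$X_i-Y_i$ jumps only while $X_i$ has a neighbour. Hence \eqref{eq:pair} yields
$\E|X_i(s)-Y_i(s)|^2\le Ck\sqrt\theta$ for $s\le\theta$.

Put $s:=\theta-\theta^{3/4}$, and let $Z$ consist of independent walks started
from $X(s)$ at time $s$. By \eqref{eq:heat}, the laws of $Z(\theta)$ and
$Y(\theta)$ are at distance at most
\[
C\theta^{-3/8}\sum_i\E|X_i(s)-Y_i(s)|\le Ck^{3/2}\theta^{-1/8}.
\]
Moreover, $Z$ and $X$ can be coupled to agree until two particles become
neighbours. With $h=\lceil\theta^{5/12}\rceil$, this happens during
$[s,\theta]$ with probability at most
$Ck^2(h\theta^{-1/2}+\theta^{3/4}h^{-2})\le Ck^2\theta^{-1/12}$, by
\eqref{eq:pair} and Doob's inequality.
\end{proof}

\section{The renewal equation and a priori estimates}\label{sec:renewal}

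The aim of this section is to bound $P_t$ up to time $T=e^m$ by a power of
$m$. We derive the renewal equation, estimate its kernel under a hypothesis on
the evolution of a single occupation variable, and then verify that
hypothesis by continuity in time.

\subsection{The renewal equation}

Set $u_t:=P_t\eta(0)\in\cB_1$, $u_t(x):=\tau_xu_t$ and
$u_t^0:=P_t^0\eta(0)=p_t*\eta(0)$. The current
\[
j_i:=g_i\,(\eta(0)-\eta(e_i))\in\cB_{r_0+1}
\]
is odd with respect to $a=e_i$, and
$L\eta(0)=\Delta\eta(0)+z\sum_i\partial_i^*j_i$. Therefore
\begin{equation}\label{eq:duhamel}
u_t=p_{t-s}*u_s+z\sum_i\int_s^t(\partial_i^*p_{t-r})*P_rj_i\,dr,
\qquad0\le s\le t.
\end{equation}

For $f\in\cX$, define the substitution and its defect by
\[
f[u_t]:=\sum_{k,A}f_{k,A}z^k\prod_{x\in A}u_t(x),\qquad
\cN_tf:=(L-\partial_t)\bigl(f[u_t]\bigr).
\]
Let $A=\{x_1,\dots,x_q\}$. Since $\partial_tu_t(x)=Lu_t(x)$, identity
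\eqref{eq:telescoping} shows that $\cN_t(z^k\chi_A)$ is $z^k$ times
\begin{equation}\label{eq:N}
\sum_b(1+zg_b)\sum_{i<l}\nabla_bu_t(x_i)\,\nabla_bu_t(x_l)
\prod_{l'<i}u_t(x_{l'})^b\prod_{l'>i,\,l'\ne l}u_t(x_{l'}).
\end{equation}
Let $Ef:=P_\theta f-f[u_\theta]$. Let $K(ds)$ be the operator-valued measure
with an atom $E$ at $s=\theta$ and density $\cN_s$ on $(\theta,\infty)$. The
derivative of $s\mapsto P_{t-s}(f[u_s])$ is $-P_{t-s}\cN_sf$. Integration over
$[\theta,t]$ gives the renewal equation
\begin{equation}\label{eq:renewal}
P_tf=f[u_t]+\int_{[0,t]}P_{t-s}K(ds)f,\qquad t\ge\theta .
\end{equation}
The substitution and $K$ preserve each $\cB_q$, $q\le m$. They also preserve
oddness, because $\mathsf R_au_t(x)=u_t(a-x)$.

\begin{lem}\label{lem:short}
For $t\le2\theta$, $\ell\ge\an t$ and $f\in\cX$,
\[
\|P_tf\|_\ell\le Cn\|f\|_\ell,\qquad
\|(P_t-P_t^0)f\|_\ell\le C\lambda\theta n^3\|f\|_\ell .
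\]
For every atom $\alpha$ and $\ell\ge\ell_\alpha+\sqrt\theta$, we have
$\|E\alpha\|_\ell\le C/m$.
\end{lem}

\begin{proof}
The weight of $\{X_1(t),\dots,X_q(t)\}$ is at most that of
$\{x_1,\dots,x_q\}$ times $\sum_l(1+|X_l(t)-x_l|/\ell)^{3/2}$. Thus $P_t^0$ has
norm at most $Cn$ for $\|\cdot\|_\ell$. The first two bounds follow from
$P_t=P_t^0+\int_0^tP^0_{t-s}\,zVP_s\,ds$, \eqref{eq:bounded} and Gronwall's
inequality, since $\lambda\theta n^2\le1$.

Next, write
\[
E\alpha=(P_\theta-P_\theta^0)\alpha
+\bigl(P_\theta^0\alpha-\alpha[u_\theta^0]\bigr)
+\bigl(\alpha[u_\theta^0]-\alpha[u_\theta]\bigr).
\]
The first and third terms have norm at most $C\lambda\theta n^5$, by the
preceding bound, telescoping and \eqref{eq:oneweight}. For the second, note
that $\chi_A[u_\theta^0]=\E\chi_{\{Y_1(\theta),\dots,Y_q(\theta)\}}$ for
independent walks $Y_l$ started from $A$. The squared weight has mean at most
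$Cn$ under the laws of both $X(\theta)$ and $Y(\theta)$. By
Lemma~\ref{lem:stirring} and the Cauchy--Schwarz inequality, the second term
has norm at most $C(n^3\theta^{-1/12})^{1/2}\le Cm^{-3/2}$.
\end{proof}

\subsection{Estimates of the kernel}

In this subsection, we fix $T'\le T$ and assume that
\begin{equation}\label{eq:hyp}
\tn{u_t-u_t^0}_t+\an t\sum_i\tn{\partial_i(u_t-u_t^0)}_t\le\frac1n,
\qquad t\le T'.
\end{equation}
By \eqref{eq:heat}, this implies
\begin{equation}\label{eq:legs}
\|u_t\|\le1+\frac1n,\qquad\tn{u_t}_t+\an t\sum_i\tn{\partial_iu_t}_t\le C .
\end{equation}
It also implies the pointwise bound
\begin{equation}\label{eq:sup}
\sup_b\|\nabla_bu_t\|_{\an t}\le C\an t^{-2}.
\end{equation}
Indeed, let $\kappa(b):=\|\nabla_bu_t\|_{\an t}$. From
$\nabla_bu_t=\tau_{e_1}\nabla_{b-e_1}u_t-\nabla_b\partial_1u_t$, we obtain
\[
\kappa(b)-\kappa(b-e_1)\le2\an t^{-1}\kappa(b-e_1)
+\|\nabla_b\partial_1u_t\|_{\an t}.
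\]
Since $\kappa$ is summable, summation along a half-line gives
$\kappa(b)\le2\an t^{-1}[u_t]_{\an t}+[\partial_1u_t]_{\an t}$, which proves
\eqref{eq:sup}.

We write $\omega_t(x):=\min\{1,x/\an t\}$. This is the factor gained from
oddness.

\begin{lem}\label{lem:kernel}
Assume \eqref{eq:hyp}, and let $\alpha$ be an atom of type $\nu$. For
$t\le T'$ and $\ell\ge\ell_\alpha+\sqrt t$,
\begin{equation}\label{eq:kernel}
\tn{\alpha[u_t]}_{t,\ell}\le Cn^3\omega_t(\ell_\alpha)^\nu,\qquad
\|\cN_t\alpha\|_\ell\le Cn^4\an t^{-3}\omega_t(\ell_\alpha)^\nu .
\end{equation}
Moreover,
\begin{equation}\label{eq:small}
\int_{[0,T']}\bigl(1+\sqrt s/\ell_\alpha\bigr)^{\nu+1/2}\,
\|K(ds)\alpha\|_{\ell_\alpha+\sqrt s}\le\frac Cm .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:norms}, the bounds \eqref{eq:legs} and \eqref{eq:sup} hold with
weight parameter $\ell$ for all translates by $|x|\le\ell_\alpha$. For
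$\nu=0$, the first estimate follows from Lemma~\ref{lem:product}, with $n^2$
in place of $n^3$. In \eqref{eq:N}, we apply \eqref{eq:oneweight}, bound one
of the two factors carrying $\nabla_b$ by \eqref{eq:sup}, and sum the other
over $b$. This gives $Cn^3\an t^{-2}\an t^{-1}$.

For $\nu=1$, it remains to obtain the factor $n\ell_\alpha/\an t$. Both
$\prod_lu_t(x_l)$ and \eqref{eq:N} make sense for arbitrary tuples $(x_l)$ and
are linear in each factor $u_t(x_l)$. We move the points one at a time from
$x_l$ to $a-x_l$, along paths through the origin. This takes at most
$2n\ell_\alpha$ unit steps, all within $\{|x|\le\ell_\alpha\}$. The change in
one step is the same expression with one factor replaced by a translate of
$\pm\partial_iu_t$. By \eqref{eq:legs}, this gains $\an t^{-1}$. In
\eqref{eq:N}, at least one of the two factors carrying $\nabla_b$ is not the
replaced one, and we apply \eqref{eq:sup} to that factor. This proves
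\eqref{eq:kernel}.

Finally, $(1+\sqrt s/\ell_\alpha)\omega_s(\ell_\alpha)\le2$ and
$\ell_\alpha\ge\sqrt\theta$. By Lemma~\ref{lem:short}, the integral in
\eqref{eq:small} is therefore at most
\[
\frac Cm+Cn^4\int_\theta^\infty s^{-3/2}(s/\theta)^{1/4}\,ds\le\frac Cm .
\qedhere
\]
\end{proof}

\subsection{Absence of secular terms}

For $\ell\ge\an t$, define
\[
h^\nu_{t,\ell}(x):=(1+x/\ell)^{3/2}\,\omega_t(x)^\nu .
\]
This function is comparable to a continuous piecewise power with successive
exponents $\nu$, $0$ and $3/2$. It is thus admissible in \eqref{eq:atoms}.

\begin{prop}\label{prop:apriori}
If $p$ is sufficiently large, then \eqref{eq:hyp} holds with $T'=T$. Moreover,
for every atom $\alpha$ of type $\nu$, $t\le T$ and $\ell\in[\an t,\infty]$,
\begin{equation}\label{eq:apriori}
\tn{P_t\alpha}_{t,\ell}\le\Lambda\,h^\nu_{t,\ell}(\ell_\alpha).
\end{equation}
\end{prop}

\begin{proof}
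Assume \eqref{eq:hyp} for some $T'\le T$. Let $B$ be the smallest constant
that can replace $\Lambda$ in \eqref{eq:apriori} for $t\le T'$. It is finite by
\eqref{eq:bounded}. For $t\le2\theta$, we have
$\omega_t(\ell_\alpha)\ge1/2$, and Lemma~\ref{lem:short} gives
\eqref{eq:apriori} with the constant $Cn^2\sqrt\theta$.

For $2\theta<t\le T'$, we use \eqref{eq:renewal}. By \eqref{eq:kernel} and the
last inequality in \eqref{eq:norms},
$\tn{\alpha[u_t]}_{t,\ell}\le Cn^3h^\nu_{t,\ell}(\ell_\alpha)$. We expand
$K(ds)\alpha$ into atoms of type $\nu$. Then \eqref{eq:norms} and
\eqref{eq:atoms} give
\[
\tn{P_{t-s}K(ds)\alpha}_{t,\ell}\le CB\,\frac{\an t}{\an{t-s}}\,
h^\nu_{t-s,\ell}(\ell_\alpha+\sqrt s)\,\|K(ds)\alpha\|_{\ell_\alpha+\sqrt s}.
\]
Note that $\sqrt s\le\ell$. For $s\le t/2$, we have $\an t\le C\an{t-s}$ and
\[
h^\nu_{t-s,\ell}(\ell_\alpha+\sqrt s)
\le C(1+\sqrt s/\ell_\alpha)^\nu\,h^\nu_{t,\ell}(\ell_\alpha).
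\]
By \eqref{eq:small}, these times contribute at most
$CBm^{-1}h^\nu_{t,\ell}(\ell_\alpha)$. For $s>t/2$, we use
$\omega_{t-s}\le1$, \eqref{eq:kernel} and
$\int_0^t\an t\an{t-s}^{-1}ds\le C\an t^2$ to obtain
\begin{equation}\label{eq:late}
\int_{t/2}^t\tn{P_{t-s}\cN_s\alpha}_{t,\ell}\,ds
\le CBn^4\an t^{-1}h^\nu_{t,\ell}(\ell_\alpha).
\end{equation}
Since $n^4\an t^{-1}\le C/m$, we conclude that $B\le Cn^3\sqrt\theta+CB/m$.
Hence $B\le\Lambda$.

The current is a finite sum of odd atoms of size at most $2\sqrt\theta$, so
\begin{equation}\label{eq:current}
\tn{P_rj_i}_r\le\Lambda\an r^{-1},\qquad r\le T'.
\end{equation}
Insert this into \eqref{eq:duhamel} with $s=0$. By \eqref{eq:heat} and
\eqref{eq:norms}, the left-hand side of \eqref{eq:hyp} is at most
\[
\lambda\Lambda\int_0^t
\Bigl(\frac1{\an{t-r}}+\frac{\an t}{\an{t-r}^2}\Bigr)\frac{\an t}{\an r^2}\,dr
\le\lambda\Lambda\log(2+T).
\]
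This is at most $1/(2n)$ when $p$ is large. The left-hand side of
\eqref{eq:hyp} is continuous in $t$ and vanishes at $t=0$. It therefore cannot
reach $1/n$ on $[0,T]$.
\end{proof}

From now on, $p$ is fixed. Equations \eqref{eq:duhamel}, \eqref{eq:heat},
\eqref{eq:legs} and \eqref{eq:current} also yield
\begin{equation}\label{eq:time}
\tn{u_t-u_{t-s}}_t\le\Lambda\sqrt s/\an t,\qquad1\le s\le t/2,\quad t\le T.
\end{equation}

\begin{rem}\label{rem:restriction}
For a local function $f$, the coefficient of $z^k$ in $P_tf$ is the $k$-th
Taylor coefficient of $\delta\mapsto e^{tL_\delta}f$ at zero. Taking $m$ of
order $k+\log(2+t)$ bounds it by $(C_f(k+\log(2+t)))^{C(k+1)}$. This does not
prove convergence of the series. Terms of order $k$ involve up to $Ck$ sites,
and the time $\theta$ needed to separate so many stirring particles grows with
$k$. This is why we must truncate, and why $N$ is bounded in
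Theorem~\ref{thm:main}.
\end{rem}

\section{Local equilibrium and Fick's law}\label{sec:fick}

We now identify the leading term of $P_tf$. For general $f$ it is a polynomial
in $u_t$, and for odd $f$ it is the divergence of such a polynomial. We then
set $z=\delta$ and return to the process \eqref{eq:generator}.

\subsection{The leading term of the semigroup}

Let $f$ and the atom $\alpha$ have type $\nu$, and let $0\le q\le\nu+1/2$. By
\eqref{eq:atoms} and \eqref{eq:small},
\begin{equation}\label{eq:moments}
\int_{[0,T]}M_q(K(ds)f)\le\frac CmM_q(f),\qquad
\int_{[0,T]}s^{1/4}M_\nu(K(ds)\alpha)\le C\ell_\alpha^{\nu+1/2}.
\end{equation}
In particular, $\bar K:=K([0,T])$ has norm at most $1/2$ for $M_\nu$ on the
elements of type $\nu$. Let $\bar x(A)$ be the barycentre of $A$, with
$\bar x(\emptyset):=0$. Define linear maps into the polynomials in $(z,\rho)$
by
\[
\Pi(z^k\chi_A):=z^k\rho^{|A|},\qquad
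\Pi_i(z^k\chi_A):=\bar x_i(A)\,z^k\rho^{|A|},
\]
and set
\[
\Psi^f:=\Pi(1-\bar K)^{-1}f,\qquad
\Psi_i^f:=\Pi_i(1-\bar K)^{-1}f\quad(f\text{ odd}).
\]
These polynomials have degree at most $n$ in $\rho$. The sums of the absolute
values of their coefficients, with weight $\lambda^k$ for $z^k$, are at most
$2M_0(f)$ and $2M_1(f)$, respectively. The leading terms are
\[
Q_t^0f:=\Psi^f(u_t),\qquad Q_t^1f:=\sum_i\partial_i\Psi_i^f(u_t).
\]
We measure the errors by $\{f\}_t^0:=\|f\|$ and by
\[
\{f\}_t^1:=\inf\Bigl\{\an t\tn{f_0}_t+\sum_{i=1}^d\tn{f_i}_t:\;
f=f_0+\sum_{i=1}^d\partial_if_i\Bigr\}.
\]
The second seminorm allows a part of the error to be in divergence form.

\begin{prop}\label{prop:fick}
For $f\in\cX$ of type $\nu$ and $t\le T$,
\[
\{P_tf-Q_t^\nu f\}_t^\nu\le\Lambda\an t^{-1/2}M_{\nu+1/2}(f).
\]
\end{prop}

\begin{proof}
We omit the superscript $\nu$. It suffices to prove
\begin{equation}\label{eq:goal}
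\{P_t\alpha-Q_t\alpha\}_t\le B\,\an t^{-1/2}\ell_\alpha^{\nu+1/2}
\end{equation}
for atoms, with $B\le\Lambda$. Lemma~\ref{lem:product}, \eqref{eq:legs} and
\eqref{eq:time} give, for $1\le s\le t/2$,
\begin{equation}\label{eq:Q}
\{Q_tf\}_t\le\Lambda M_\nu(f),\qquad
\{Q_tf-Q_{t-s}f\}_t\le\Lambda s^{1/4}\an t^{-1/2}M_\nu(f).
\end{equation}
Together with \eqref{eq:apriori}, this shows that the smallest constant $B$ in
\eqref{eq:goal} is finite. It also proves \eqref{eq:goal} with the constant
$\Lambda$ when $\an t\le2\ell_\alpha$.

Let $\an t>2\ell_\alpha$, so that $t>2\theta$. We first show that
\begin{equation}\label{eq:taylor}
\{\alpha[u_t]-Q_t(1-\bar K)\alpha\}_t\le\Lambda\ell_\alpha^{\nu+1}/\an t .
\end{equation}
For $|y|\le\ell_\alpha$, we have $\tn{u_t(y)-u_t}_t\le C\ell_\alpha/\an t$.
For $\nu=0$, \eqref{eq:taylor} follows by telescoping. For $\nu=1$, let
$q:=|A|\ge1$. Apply \eqref{eq:telescoping} with $f_l=u_t$, both to
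$\prod_{y\in A}u_t(y)$ and to each $u_t(y)^q$. The linear terms agree after
averaging over $y\in A$, and Lemma~\ref{lem:product} gives
\[
\tn{\chi_A[u_t]-q^{-1}\textstyle\sum_{y\in A}\tau_y(u_t^q)}_t
\le\Lambda\ell_\alpha^2/\an t^2 .
\]
Following a shortest path from $0$ to $y$, we can write
\[
\tau_y(u_t^q)-u_t^q=\sum_i\partial_i\bigl(y_iu_t^q+f_{i,y}\bigr),\qquad
\tn{f_{i,y}}_t\le\Lambda\ell_\alpha^2/\an t .
\]
Here $f_{i,y}$ is a sum of $|y_i|$ terms $\pm(\tau_{y'}-1)u_t^q$ with
$|y'|\le|y|$. Thus
$\chi_A[u_t]=u_t^q+\sum_i\bar x_i(A)\partial_i(u_t^q)$, up to an error of size
$\Lambda\ell_\alpha^2/\an t$ in $\{\cdot\}_t^1$. The same holds for $a-A$, and
the term $u_t^q$ cancels in the difference. This proves \eqref{eq:taylor}.

By \eqref{eq:renewal},
\begin{align*}
P_t\alpha-Q_t\alpha={}&\bigl(\alpha[u_t]-Q_t(1-\bar K)\alpha\bigr)
+\int_{[0,t/2]}(P_{t-s}-Q_{t-s})K(ds)\alpha\\
&+\int_{[0,t/2]}(Q_{t-s}-Q_t)K(ds)\alpha
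+\int_{t/2}^tP_{t-s}\cN_s\alpha\,ds-\int_{t/2}^TQ_t\cN_s\alpha\,ds .
\end{align*}
We estimate the five terms in units of $\an t^{-1/2}\ell_\alpha^{\nu+1/2}$.
The first is at most $\Lambda$ by \eqref{eq:taylor}. The second is at most
$CB/m$, by the first bound in \eqref{eq:moments} and
$\{\cdot\}_t\le C\{\cdot\}_{t-s}$. The third and fifth are at most $\Lambda$,
by \eqref{eq:Q} and the second bound in \eqref{eq:moments}. The fourth is at
most $\Lambda$ by \eqref{eq:late}, used with $\ell=\infty$ if $\nu=0$ and with
$\ell=\an t$ if $\nu=1$. Hence $B\le\Lambda+CB/m$, and the claim follows.
\end{proof}

Applied to the currents, the proposition gives Fick's law in the form
\begin{equation}\label{eq:fick}
\begin{gathered}
P_tj_i=\sum_l\partial_l\bigl(\Psi_l^{j_i}(u_t)+w_{il,t}\bigr)+w_{i,t},\\
\tn{w_{il,t}}_t+\an t\tn{w_{i,t}}_t\le\Lambda\an t^{-1/2}.
\end{gathered}
\end{equation}
We may take the errors in $\cB_{r_0+1}$. Indeed, deleting the monomials
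outside this space commutes with translations and exchanges and decreases all
norms. We may also take them piecewise continuous in $t$, by choosing
$w_{il,t}$ constant between the points of a sufficiently fine time grid.

\subsection{Return to the particle system}

We now choose
\[
m:=\lfloor\delta^{-2\gamma}\rfloor .
\]
Only finitely many quantities $\Lambda=Cm^c$ occur in the paper. We take
$\gamma$ so small that $2\gamma c\le1/20$ for all of them and
$\delta\le\lambda^2$, and then take $\delta_0$ sufficiently small. In
particular, $N^2\le T$ in Theorem~\ref{thm:main}. The number
$\eps:=(\delta/\lambda)^m\le T^{-p\log m}$ is smaller than any fixed negative
power of $T$ for large $m$. We call a quantity \emph{negligible} if it is
bounded by $\eps\Lambda T^c$.

Let $\hat f$ be the function of $\eta$ obtained from $f\in\cB$ by setting
$z=\delta$. We have $\sup|\hat f|\le\|f\|$. Evaluation does not increase any of
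the norms of Section~\ref{sec:notation}, and the norms of $\widehat{zf}$ are at
most $\delta$ times those of $f$. Terms discarded by the rule $z^{m+1}=0$ gain
a factor $\eps$ under evaluation. Hence
\[
\sup|\widehat{ff'}-\hat f\hat f'|\le\eps\|f\|\|f'\|,\qquad
\sup|L_\delta\hat f-\widehat{Lf}|\le\eps\Lambda\|f\|\quad(f\in\cX).
\]
For $f\in\cX$, the oscillations of $\hat f$ in the individual coordinates are
summable. Thus $\hat f$ lies in the domain of $L_\delta$
\cite[Theorem I.3.9]{Liggett}. Since $\|P_rf\|\le\Lambda\|f\|$ by
\eqref{eq:apriori}, Dynkin's formula gives the following statement.

\begin{lem}\label{lem:martingale}
Let $f\in\cX$, $t\le T$ and $F_s:=\widehat{P_{t-s}f}$. Then
$(F_s(\eta_s))_{s\le t}$ is the sum of a martingale and an absolutely
continuous process bounded by $\eps\Lambda T\|f\|$. The predictable quadratic
variation has density $\sum_b(1+\delta g_b)(\nabla_bF_s)^2$.
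\end{lem}

Put $U_t:=\hat u_t$ and $U_t(x):=\tau_xU_t$. These functions take values in
$J:=[-1-1/n,1+1/n]$. Lemma~\ref{lem:martingale} and
Proposition~\ref{prop:fick} imply that, for every initial configuration
$\eta$,
\begin{equation}\label{eq:local}
\bigl|\E_\eta\hat f(\eta_t)-\hat\Psi^f(U_t(\eta))\bigr|
\le\Lambda\an t^{-1/2}M_{1/2}(f),\qquad t\le T .
\end{equation}
The polynomial $\hat\Psi^f$ has Lipschitz constant at most $\Lambda\|f\|$ on
$J$.

We define the diffusion matrix by
\[
\Phi_{il}(\rho):=\I_{\{i=l\}}\rho-\delta\hat\Psi_l^{j_i}(\rho),\qquad
D:=\Phi'.
\]
Then $\|D-\Id\|_{C^8(J)}\le\delta\Lambda$. Evaluating
$\partial_tu_t=\Delta u_t+z\sum_i\partial_i^*P_tj_i$ and using \eqref{eq:fick},
we arrive at the exact equation
\begin{equation}\label{eq:closed}
\partial_tU_t=-\sum_{i,l}\partial_i^*\partial_l
\bigl(\Phi_{il}(U_t)+a_{il,t}\bigr)+\sum_i\partial_i^*a_{i,t},
\end{equation}
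where
\[
a_{i,t}:=\widehat{zw_{i,t}},\qquad
a_{il,t}:=\delta\hat\Psi_l^{j_i}(U_t)-\widehat{z\Psi_l^{j_i}(u_t)}
-\widehat{zw_{il,t}} .
\]
The first two terms of $a_{il,t}$ differ only by discarded powers of $z$. By
the last assertion of Lemma~\ref{lem:product}, their difference has norm at
most $\eps\Lambda$. Therefore
\begin{equation}\label{eq:errors}
\tn{a_{il,t}}_t+\an t\tn{a_{i,t}}_t\le\an t^{-1/2},\qquad t\le T.
\end{equation}

\section{Quantitative hydrodynamics and Gaussian approximation}
\label{sec:proofs}

This section completes the proofs. We compare \eqref{eq:closed} with
\eqref{eq:pde}, which gives the statements on expectations. We then linearize
\eqref{eq:closed} to find the effect of one jump on a later observation, which
identifies the noise. Here $C$ may also depend on $\rho_*$ and the test
functions, but the exponents in $\Lambda$ do not.

By \cite[Theorems V.8.1 and IV.5.1]{LSU} and the maximum principle,
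\eqref{eq:pde} has a classical solution with values in $[0,1]$. Its derivatives
$\partial_t^j\partial_y^\beta\rho$ with $2j+|\beta|\le4$ are bounded on
$[0,1]\times\R^d$. The bounds are uniform in $\delta$, since $D$ is close to
$\Id$ in $C^8$. The same derivatives of the solution $\psi$ of
\eqref{eq:backward} are bounded by $Ce^{-|y|}$, by the Schauder estimates
applied to $\psi$ times a smooth exponential weight. We write
$\rho_t^N(x):=\rho_{t/N^2}(x/N)$.

\subsection{The mean profile and the stationary measures}

\begin{lem}\label{lem:profile}
For $r,s\ge0$ with $r+s\le N^2$,
\[
\sup_x\bigl\|U_r(x)(\eta_s)-\rho^N_{s+r}(x)\bigr\|_{L^2(\p)}
\le\Lambda\an r^{-1/2}.
\]
If $\rho_*$ is constant, this holds for $r+s\le T$, uniformly in $\rho_*$.
\end{lem}

\begin{proof}
Let $s=0$, and denote the left-hand side by $W(r)$. By Taylor's formula,
$\partial_t\rho^N=-\sum\partial_i^*\partial_l\Phi_{il}(\rho^N)+O(N^{-3})$.
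There is no error term if $\rho_*$ is constant. By independence,
$e^{r\Delta}(\eta_0-\rho_0^N)(x)$ has $L^2(\p)$ norm at most
$\|p_r\|_{\ell^2}\le C\an r^{-1/2}$. We subtract the equation for $\rho^N$
from \eqref{eq:closed} and use Duhamel's formula for $\Delta$. With
\eqref{eq:heat} and \eqref{eq:errors}, this gives
\[
W(r)\le\frac C{\an r^{1/2}}
+C\int_0^r\Bigl(\frac{\delta\Lambda W(r')+\an{r'}^{-1/2}}{\an{r-r'}^2}
+\frac{\an{r'}^{-3/2}}{\an{r-r'}}\Bigr)dr'+\frac{Cr}{N^3}.
\]
The coefficient of $W(r')$ does not depend on $\rho_*$. Thus
$W_*:=\sup_r\an r^{1/2}W(r)$ satisfies $W_*\le Cm+\delta\Lambda W_*$, with
$\delta\Lambda\le1/2$. This proves the claim for $s=0$.

For general $s$, Lemma~\ref{lem:martingale}, \eqref{eq:legs} and
\eqref{eq:sup} show that, up to a negligible term,
\[
\E|U_r(x)(\eta_s)-U_{r+s}(x)(\eta_0)|^2\le C\int_r^{r+s}\an{r'}^{-3}dr'
\le C\an r^{-1}.\qedhere
\]
\end{proof}

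We define $\mu_\rho$ as the law of $\eta_T$ when $\eta_0$ has the Bernoulli law
of density $\rho$. It is translation-invariant, has density $\rho$, and is
weakly continuous in $\rho$. By \eqref{eq:local} and Lemma~\ref{lem:profile}
for a constant profile,
\begin{equation}\label{eq:mu}
|\mu_\rho(\hat f)-\hat\Psi^f(\rho)|\le\Lambda T^{-1/4}M_{1/2}(f),
\qquad f\in\cX .
\end{equation}
The same two results for the profile $\rho_*$ then give, for $s\le N^2$,
\begin{equation}\label{eq:conditional}
\bigl\|\E[\tau_x\hat f(\eta_s)\mid\eta_0]-\mu_{\rho_s^N(x)}(\hat f)
\bigr\|_{L^2(\p)}\le\Lambda\an s^{-1/2}M_{1/2}(f).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:stationary}]
Let $\pi$ be the law of $\E_\eta\eta_T(0)\in[0,1]$ when $\eta$ has law $\mu$.
This variable differs from $U_T(\eta)$ by a negligible amount. For $A$ as in
the statement, $\chi_A\in\cX$ and
$M_{1/2}(\chi_A)\le\Lambda\exp(\delta^{-\gamma})$. Integrate \eqref{eq:local}
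with $t=T$ against $\mu$, and use stationarity and \eqref{eq:mu}. The
difference in the statement is at most $\Lambda\exp(\delta^{-\gamma}-m/4)$,
which is smaller than $\exp(-\delta^{-\gamma})$.
\end{proof}

We will also need a law of large numbers for spatial averages.

\begin{lem}\label{lem:lln}
Let $f\in\cX$, $s\le N^2$ and $|\phi(x)|\le Ce^{-|x|/N}$. Then
\[
\E\Bigl|N^{-d}\sum_x\phi(x)
\bigl(\tau_x\hat f(\eta_s)-\mu_{\rho_s^N(x)}(\hat f)\bigr)\Bigr|
\le\Lambda\an s^{-1/2}M_{1/2}(f).
\]
\end{lem}

\begin{proof}
Let $f_\phi:=\sum_x\phi(x)\tau_xf$. By Young's inequality and
\eqref{eq:apriori} with $\ell=\infty$,
\[
\sum_b\|\nabla_bP_rf_\phi\|^2\le\|\phi\|_{\ell^2}^2\,[P_rf]_\infty^2
\le\Lambda N^d\an r^{-2}\|f\|^2 .
\]
Integrate over $r\le s$ and use Lemma~\ref{lem:martingale}. The conditional
variance of $\hat f_\phi(\eta_s)$ given $\eta_0$ is at most
$\Lambda N^d\|f\|^2$. Since $N^{-d/2}\le C\an s^{-1/2}$, the claim follows from
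\eqref{eq:conditional}.
\end{proof}

\subsection{Linear response and the noise coefficient}

A jump across a bond displaces a particle and also changes the subsequent
currents. Its total effect is the vector
\[
\Xi_i:=(\eta(0)-\eta(e_i))\,e_i
+z\int_0^T\sum_y\nabla_{b(0,i)}\tau_yw_r\,dr\in(\cB_1)^d,
\qquad w_r:=(w_{l,r})_{l\le d}.
\]
We have $\nabla_{b(0,i)}\tau_yw_r=\tau_y\nabla_{b(-y,i)}w_r$. Every monomial
$\chi_A$ of $\nabla_{b(-y,i)}w_r$ meets $b(-y,i)$, so that $|y|\le r(A)+1$ and
$r(A+y)\le2r(A)+1$. Since $[w_r]_{\an r}\le\Lambda\an r^{-5/2}$ by
\eqref{eq:fick}, it follows that
\begin{equation}\label{eq:Xi}
\begin{gathered}
\sum_y\Bigl(1+\frac{|y|}{\an r}\Bigr)\|\nabla_{b(0,i)}\tau_yw_r\|
\le\Lambda\an r^{-5/2},\\
M_{1/2}(\Xi_i)\le\Lambda+\Lambda\int_0^T\an r^{-2}dr\le\Lambda .
\end{gathered}
\end{equation}
We define
\[
\sigma(\rho):=\frac12\sum_i
\mu_\rho\bigl((1+\delta g_i)\,\hat\Xi_i\otimes\hat\Xi_i\bigr).
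\]
This matrix is nonnegative definite and continuous in $\rho$. Up to a
negligible term, it equals $\mu_\rho(\hat{\mathsf q})$, where
$\mathsf q:=\frac12\sum_i(1+zg_i)\Xi_i\otimes\Xi_i$ has entries in $\cB_2$ and
$M_{1/2}(\mathsf q)\le\Lambda$. By \eqref{eq:mu}, $\sigma$ is within
$\Lambda T^{-1/4}$ of a function with Lipschitz constant $\Lambda$.

Let $\nabla_x^{\rm fl}$ denote the change of a function when $\eta(x)$ is
replaced by $1-\eta(x)$. For a random field $Z$ on $\Z^d$, put
$\|Z\|_*^2:=N^{-d}\sum_x\E|Z(x)|^2$.

\begin{lem}\label{lem:response}
Let $t\le1$, $\varphi\in C_c^\infty(\R^d)$, and let $\psi$ solve
\eqref{eq:backward}. For $s\le tN^2$, put $S:=tN^2-s$ and
$F_s:=\sum_y\varphi(y/N)U_S(y)$. Then, as fields indexed by $x$,
\begin{align}
\bigl\|N\nabla_{b(x,i)}F_s(\eta_s)
-\tau_x\hat\Xi_i(\eta_s)\cdot\grad\psi_{s/N^2}(x/N)\bigr\|_*
&\le\Lambda\an S^{-1/2},\label{eq:bond}\\
\bigl\|\nabla_x^{\rm fl}F_0(\eta_0)-(1-2\eta_0(x))\,\psi_0(x/N)\bigr\|_*
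&\le\Lambda N^{-1/2}.\label{eq:flip}
\end{align}
\end{lem}

\begin{proof}
Let $\nabla$ stand for either $\nabla_{b(x,i)}$ or $\nabla_x^{\rm fl}$. All
functions of the configuration are evaluated at $\eta_s$. Set
\[
v_r(y):=\nabla U_r(x+y),\qquad
\psi_r^N(y):=\psi_{(s+r)/N^2}\bigl((x+y)/N\bigr).
\]
We differentiate $\sum_y\psi_r^N(y)v_r(y)$ in $r$, insert \eqref{eq:closed} and
sum by parts. We have
\[
\bigl|\nabla\Phi(U_r(x+y))-D(\rho^N_{s+r}(x+y))v_r(y)\bigr|
\le C|v_r(y)|\bigl(d_r(y)+|v_r(y)|\bigr),
\]
where $d_r(y):=|U_r(x+y)-\rho^N_{s+r}(x+y)|$. The term with $D$ cancels
against $\partial_r\psi_r^N$ by \eqref{eq:backward}, up to the error of the
finite differences. We obtain
\begin{equation}\label{eq:response}
\nabla F_s=\sum_y\psi_0^N(y)v_0(y)
+\int_0^S\sum_{y,l}\partial_l\psi_r^N(y)\,\nabla\tau_{x+y}a_{l,r}\,dr
+\mathcal R(x),
\end{equation}
with
\begin{gather*}
|\mathcal R(x)|\le\frac C{N^2}\int_0^S\sum_ye^{-|x+y|/N}\,Z_r(x,y)\,dr,\\
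Z_r(x,y):=|v_r(y)|\Bigl(d_r(y)+|v_r(y)|+\frac1N\Bigr)
+\sum_{l,l'}|\nabla\tau_{x+y}a_{ll',r}| .
\end{gather*}

Consider first $\nabla=\nabla_{b(x,i)}$. Then
$|v_r(y)|\le\|\nabla_{b(-y,i)}u_r\|$, and these bounds sum to at most
$C\an r^{-1}$. By Lemma~\ref{lem:profile} and \eqref{eq:errors},
\[
\sum_y\sup_x\|Z_r(x,y)\|_{L^2(\p)}\le\Lambda\an r^{-3/2}.
\]
Minkowski's inequality gives
$\|N\mathcal R\|_*\le\Lambda N^{-1}\int_0^{N^2}\an r^{-3/2}dr\le\Lambda N^{-1/2}$.
The first term of \eqref{eq:response} equals
$(\eta_s(x)-\eta_s(x+e_i))\partial_i\psi_0^N(0)$. For fixed $y$ and $r\le S$,
\[
\bigl\|N\partial_l\psi_r^N(y)-\partial_{y_l}\psi_{s/N^2}(x/N)\bigr\|_*
\le C(|y|+\an r)/N .
\]
By \eqref{eq:Xi}, making this replacement in $N$ times \eqref{eq:response}
costs at most $\Lambda N^{-1/2}$. Extending the integral from $[0,S]$ to
$[0,T]$ then costs at most $\Lambda\an S^{-1/2}$. This proves \eqref{eq:bond}.

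Now let $\nabla=\nabla_x^{\rm fl}$ and $s=0$. For polynomials of degree at most
$n^2$, which include all those in \eqref{eq:closed}, we have
$\sum_y\|\nabla_y^{\rm fl}f\|\le3n^2\|f\|$. Thus the bounds
$|v_r(y)|\le\|\nabla_{-y}^{\rm fl}u_r\|$ sum to at most $\Lambda$. Summation
along a half-line, as in the proof of \eqref{eq:sup}, shows that each of them
is at most $\Lambda\|\partial_1u_r\|\le\Lambda\an r^{-1}$. Hence
$\sum_y\sup_x\|Z_r(x,y)\|_{L^2(\p)}\le\Lambda\an r^{-1/2}$. The last two terms
of \eqref{eq:response} therefore have norm at most
\[
\frac\Lambda N\int_0^{N^2}\an r^{-3/2}dr
+\frac\Lambda{N^2}\int_0^{N^2}\an r^{-1/2}dr\le\Lambda N^{-1/2}.
\]
The first term equals $(1-2\eta_0(x))\psi_0(x/N)$, which proves
\eqref{eq:flip}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Since $N\ge\delta^{-1}$, our choice of $\gamma$ gives
$\Lambda N^{-1/2}\le CN^{-1/3}$.

\subsubsection{Proof of \eqref{eq:coefficients} and \eqref{eq:main_mean}}

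We have seen that $\|D-\Id\|_{C^8(J)}\le\delta\Lambda$. By \eqref{eq:Xi},
$\hat\Xi_i=(\eta(0)-\eta(e_i))e_i+O(\delta\Lambda)$. Let
$f:=(\eta(0)-\eta(e_i))^2$. The coefficient of $z^0$ in $P_Tf$ is $P_T^0f$, so
$\sup|\widehat{P_Tf}-P_T^0f|\le\Lambda\delta/\lambda$, and $1/\lambda$ is a
power of $m$. Bernoulli measures are invariant for $P_t^0$. Hence
$\mu_\rho(f)=2\rho(1-\rho)+O(\delta\Lambda)$, and \eqref{eq:coefficients}
follows.

If a local function $f$ depends on at most $m$ sites, then $f\in\cX$, and
\eqref{eq:main_mean} follows from \eqref{eq:conditional} with $s=tN^2$.
Otherwise, $N\le e^m$ is bounded in terms of $f$, and \eqref{eq:main_mean} is
trivial.

\subsubsection{Proof of \eqref{eq:main_clt}}

Assume that $\|G\|_{C_b^3}\le1$. Let $F_s^l$ and $\psi^l$ be associated with
$(t_l,\varphi_l)$ as in Lemma~\ref{lem:response}, and set $\psi^l:=0$ after
time $t_l$. By Lemma~\ref{lem:martingale}, there is an $\R^k$-valued martingale
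$(Y_s)_{s\le N^2}$ with
\[
Y_0^l=N^{-d/2}\bigl(F_0^l(\eta_0)-\E F_0^l(\eta_0)\bigr),
\]
such that $Y^l_{N^2}-\zeta^N_{t_l}(\varphi_l)$ is negligible. An exchange
across $b$ at time $s$ changes $Y^l$ by
$\beta_{b,s}^l:=N^{-d/2}\I_{\{s\le t_lN^2\}}\nabla_bF_s^l$. By \eqref{eq:legs},
$|\beta_{b,s}|\le CN^{-d/2}$. Put
\begin{align*}
\Gamma_s&:=\sum_b(1+\delta g_b)\,\beta_{b,s}\otimes\beta_{b,s},\\
\Sigma_s^{ll'}&:=\frac2{N^2}\int_{\R^d}
\bigl(\grad\psi^l\cdot\sigma(\rho)\grad\psi^{l'}\bigr)(s/N^2,y)\,dy .
\end{align*}

By \eqref{eq:bond} and the Cauchy--Schwarz inequality, $N^2\Gamma_s^{ll'}$ can
be replaced by
\[
2N^{-d}\sum_x\grad\psi^l_{s/N^2}(x/N)\cdot
\tau_x\hat{\mathsf q}(\eta_s)\,\grad\psi^{l'}_{s/N^2}(x/N),
\]
with an $L^1(\p)$ error of at most $\Lambda\sum_j\an{|t_jN^2-s|}^{-1/2}$. By
Lemma~\ref{lem:lln}, replacing $\tau_x\hat{\mathsf q}(\eta_s)$ by
$\sigma(\rho_s^N(x))$ costs $\Lambda\an s^{-1/2}$. The resulting Riemann sum is
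within $\Lambda(N^{-1}+T^{-1/4})$ of $N^2\Sigma_s^{ll'}$. Consequently,
\begin{equation}\label{eq:bracket}
\int_0^{N^2}\E|\Gamma_s-\Sigma_s|\,ds\le\Lambda N^{-1/2},\qquad
\int_0^{N^2}\E|\Gamma_s|\,ds\le\Lambda .
\end{equation}

Let $Z_s$ be a centered Gaussian vector with covariance
$\int_s^{N^2}\Sigma_r\,dr$, and let $H_s(y):=\E\,G(y+Z_s)$. Then
$\|H_s\|_{C_b^3}\le1$ and
$\partial_sH_s+\frac12\operatorname{tr}(\Sigma_s\operatorname{Hess}H_s)=0$ for
almost every $s$. It\^o's formula for $H_s(Y_s)$, a third-order Taylor
expansion of the jumps and \eqref{eq:bracket} give
\[
|\E\,G(Y_{N^2})-\E H_0(Y_0)|
\le C\int_0^{N^2}\bigl(\E|\Gamma_s-\Sigma_s|+N^{-d/2}\E|\Gamma_s|\bigr)ds
\le\Lambda N^{-1/2}.
\]

It remains to treat the initial value. By \eqref{eq:flip} and the Efron--Stein
inequality, $Y_0^l$ is within $\Lambda N^{-1/2}$ in $L^2(\p)$ of
\[
N^{-d/2}\sum_x\psi_0^l(x/N)\bigl(\eta_0(x)-\rho_*(x/N)\bigr).
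\]
This vector is a sum of independent centered vectors whose third absolute
moments add up to at most $CN^{-d/2}$. Its covariance is within $C/N$ of that
of $(\xi_0(\psi_0^l))_{l\le k}$. Lindeberg's replacement argument yields
\[
\bigl|\E H_0(Y_0)-\E H_0\bigl((\xi_0(\psi_0^l))_{l\le k}\bigr)\bigr|
\le\Lambda N^{-1/2}.
\]
By the definition of $\xi$, the last expectation equals
$\E\,G((\xi_{t_l}(\varphi_l))_{l\le k})$. This proves \eqref{eq:main_clt} and
completes the proof of Theorem~\ref{thm:main}.\qed

\end{document}
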